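\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Translation distance is bounded]
{Translation distance is bounded in each $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a fibered knot or link in a closed orientable $3$-manifold
$M$. Its monodromy acts on the arc complex of the fiber, and the least
distance by which it moves a vertex is its translation distance. We prove
Schleimer's conjecture that this distance is bounded by a constant
depending only on $M$. The proof reads a short path in the arc complex
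from the levels of a surface in a finite cover. To bring the path back
down, we show that a covering of surfaces distorts the complex of arcs
based at one boundary circle by an amount that depends on the degree but
not on the genus.
\end{abstract}

\maketitle

\section*{Introduction}

A knot $K$ in a closed orientable $3$-manifold $M$ is \textit{fibered} if
its complement fibers over the circle with a Seifert surface $F$ as fiber.
The monodromy $\varphi$ acts on the \textit{arc complex} of $F$, whose
vertices are the isotopy classes of essential arcs. The minimum distance
from a vertex to its image is the \textit{translation distance} of
$\varphi$.

Every homeomorphism of $F$ fixing the boundary is the monodromy of a knot
in some manifold, so translation distance can be arbitrarily large.
S.~Schleimer conjectured that for the fibered knots of a single manifold
$M$ it is at most a constant $t(M)$; see \cite[Conjecture~1.5]{Stas} and
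\cite{Thompson}.

T.~Saito and R.~Yamamoto \cite{SY} obtained a bound for plumbings of Hopf
bands. A.~Stas \cite{Stas}, extending work of D.~Bachman and S.~Schleimer
\cite{BS}, obtained one in terms of an essential surface of nonzero slope
in the exterior of $K$. The closest results are those of J.~Johnson
\cite{Johnson} and M.~Cengiz \cite{Cengiz}, who work in the larger complex
of arcs and closed curves. They show that if the translation distance
there is large enough, then $K$ induces the unique Heegaard splitting of
$M$ of minimal genus. Cengiz gives a threshold in terms of the Heegaard
genus, and gives absolute bounds for $S^3$ and lens spaces. This leaves
little of the conjecture open for the larger complex, but it does not
decide it for arcs. A map supported in a proper subsurface containing
$\partial F$ can fix a curve and still move every arc very far.

A related result is the theorem of S.~Cho, D.~McCullough and A.~Seo
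\cite{CMS} that the arc distance of a $1$-bridge position equals its level
number. Their idea is that a surface arranged in parallel levels records a
path in an arc complex, with one step for each change of level. In our proof the
fibers of $K$ play a role similar to these levels. A suitable surface punctured by $K$ records a
path from an arc to its image at each of its punctures, and one of these
paths is short.

There need not be such a surface of bounded genus in $M$. The theorems of
I.~Agol and D.~Wise supply one in a fixed finite cover of a geometric piece
of $M$, but the path then lies in a cover of the fiber. K.~Rafi and
S.~Schleimer \cite{RS} proved that coverings induce quasi-isometric
embeddings of curve complexes. Explicit constants were found by D.~Futer
and S.~Schleimer \cite{FS} for arcs on once-punctured surfaces, and by
T.~Aougab, P.~Patel and S.~Taylor \cite{APT} for curves. These constants
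depend on the genus, which is unbounded in our problem.
Theorem~\ref{thm:cover} removes this dependence for arcs.

The main result is Theorem~\ref{thm:main}. It allows links, and manifolds
with torus boundary, and it gives the existence of $t(M)$ as
Corollary~\ref{cor:main}. The conjecture as stated in \cite{Stas} also
proposes a value for $t(S^3)$. Our constants are very large, and we do not
address that value.

\section{Leveling a surface}
\label{sec:leveling}

Throughout, $N$ is a compact connected orientable $3$-manifold whose
boundary is empty or consists of tori. A \textit{book} in $N$ is a
nonempty link $L$ in the interior of $N$, together with a fibration
$\pi\colon N-L\to\mathbb{R}/\mathbb{Z}$ that is the angular coordinate on
the disks of a tubular neighborhood $L\times D^2$. We write $E$ for the
exterior of $L$. The fibers $F_t$ of $E$ are the \textit{pages}; we put
$F=F_0$ and call the monodromy $\varphi$. A meridian of $L$ meets each page
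once, so $F$ is connected and $\varphi$ preserves each boundary circle of
$F$ adjacent to $L$. We always assume that $\chi(F)<0$. Then $E$ is
irreducible and $\partial E$ is incompressible. Surfaces are compact and
orientable, and incompressible surfaces have no sphere components.

A connected properly embedded surface $R\subset E$ is \textit{leveled} if
the following hold.
\begin{enumerate}
\item On some of the tori around $L$, the boundary of $R$ consists of
meridians transverse to the pages. There are $v\geq 1$ of these in all,
and we call them the \textit{meridians of $R$}.
\item All but finitely many pages are transverse to $R$ and $\partial R$.
Each remaining page meets $R$ in a finite graph containing at most two
points of tangency, each of valence at most four.
\item If $F_t$ is a transverse page, then every arc of $R\cap F_t$ with an
end on a meridian of $R$ is essential in $F_t$.
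\end{enumerate}
Condition (2) holds for a generic surface, and for every member of a
generic one-parameter family \cite{Cerf}. No condition is placed on the
circles of $R\cap F_t$.

The \textit{ratio} of $R$ is $-\chi(R)/v$. If $R$ is obtained from a
surface $P$ by removing a disk for each meridian, then its ratio is
$1-\chi(P)/v\leq 1+|\chi(P)|$. We have two sources of leveled surfaces.

\begin{lemma}
\label{lem:essential}
Let $(L,\pi)$ be a book in $N$.
\begin{enumerate}
\item[(a)] If $N$ is reducible, or if a component of $L$ bounds an embedded
disk in $N$, then there is a leveled surface of ratio at most $1$.
\item[(b)] If $N$ is irreducible and $L$ cannot be isotoped off a properly
embedded incompressible surface $P$, then there is a leveled surface of
ratio at most $1+|\chi(P')|$ for some component $P'$ of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), let $P$ be a sphere that bounds no ball, or a disk bounded by the
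given component, whose interior meets $L$ in as few points as possible.
There is at least one such point, because $E$ is irreducible and
$\partial E$ is incompressible. In (b), minimize $|P\cap L|$ by isotopy.
In each case $P\cap E$ is incompressible in $E$. Indeed, a compression
would give a sphere or disk with fewer intersections in (a), and an isotopy
across a ball removing intersections in (b).

Let $R$ be a component of $P\cap E$ that has a meridian in its boundary,
positioned to satisfy (1) and (2). It is not a boundary-parallel annulus,
since the corresponding component of $P$ would then be a sphere bounding a
ball. As $E$ is irreducible with torus boundary, $R$ is therefore
boundary-incompressible. Suppose that (3) fails, and take an outermost
inessential arc in the disk that the offending arc cuts from $F_t$. It
joins two different meridians, so it is essential in $R$. After circles of
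intersection are removed, its disk is a boundary compression, which is a
contradiction.
\end{proof}

The next proof is D.~Gabai's thin position argument \cite{Gabai}, applied
to all pages at once. Thin position is put to similar use in
\cite{Thompson,Cengiz}.

\begin{lemma}
\label{lem:thin}
Let $P$ be a connected surface, and let $P\times[0,1]\subset N$ meet
$\partial N$ in $\partial P\times[0,1]$. Suppose that $(L,\pi)$ is a book
with $L\subset P\times(0,1)$. Then there is a leveled surface of ratio at
most $1+|\chi(P)|$, or some component of $L$ is isotopic in $N$ to a simple
closed curve in a surface $P_s=P\times\{s\}$.
\end{lemma}

\begin{proof}
Consider the links in $P\times(0,1)$ that are isotopic to $L$ in $N$ and
whose height is a Morse function with distinct critical values. For such a
link, let $w$ be the largest number of points in which it meets a regular
level $P_s$. Let $n$ be the number of intervals of regular values on which
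$w$ is attained. Moving the book by an ambient isotopy, we may assume that
$L$ minimizes $(w,n)$ lexicographically. Let $(s_0,s_1)$ be one of the $n$
intervals. Then $L$ has a minimum at height $s_0$ and a maximum at height
$s_1$.

Extend the pages to $L$. An \textit{upper disk} for $s\in(s_0,s_1)$ is a
disk in a page, bounded by an arc of transverse intersection with $P_s$ and
an arc of $L$ whose interior lies above $P_s$. Its interior may meet $P_s$.
\textit{Lower disks} are defined in the same way. Such disks persist under
small changes of $s$ and of the page. A page that leaves the maximum in a
downward direction contains an upper disk for every $s$ close to $s_1$.
Likewise there are lower disks for $s$ close to $s_0$.

Suppose that some $s$ has disks of both kinds. We may take them in
different pages, so that they meet only at common corners on $L$. Push the
two arcs of $L$ across the disks into $P_s$. If both corners are common,
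this moves a component of $L$ into $P_s$. If one is common, tilt the
resulting horizontal arc to make it monotone. If none is common, put the
former upper arc just below $P_s$ with one maximum, and the former lower
arc just above $P_s$ with one minimum. In the last two cases the number of
intersections with regular levels drops throughout $(s_0,s_1)$. Elsewhere
it does not increase and no critical values are added. This contradicts
minimality.

So we may assume that no $s$ has both kinds of disk. Choose a compact
interval $J\subset(s_0,s_1)$ with a lower disk at one end and an upper disk
at the other. Shrink the neighborhood of $L$ and perturb $\pi$ away from
$L$, so that $P_s\cap E$ satisfies (1) and (2) for all $s\in J$. The
preceding paragraph applies equally to the perturbed book. Since $J$ is
connected, some $s\in J$ has neither kind of disk. Then $P_s\cap E$
satisfies (3), for an outermost inessential arc would cut off an upper or a
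lower disk.
\end{proof}

\section{The arc complex}
\label{sec:complex}

Let $F$ be a connected surface with $\chi(F)<0$, and let $C$ be one of its
boundary circles. The vertices of the \textit{arc complex} $\A(F,C)$ are
the isotopy classes of essential properly embedded arcs with both ends on
$C$. Ends may slide during an isotopy. Vertices span a simplex when they
have disjoint representatives, and $\dist$ denotes distance in the
$1$-skeleton. If $a$ and $b$ have geometric intersection number $i(a,b)$,
then
\[
\dist(a,b)\leq i(a,b)+1 .
\]
This follows from the usual surgery, as in \cite[Section~2]{CMS}. One
follows $b$ to its first intersection with $a$ and continues along $a$,
obtaining an essential arc that misses $a$ and meets $b$ fewer times.

Collapse $C$ to a point $*$, so that arcs become loops at $*$. A graph
embedded in the resulting surface is \textit{small} if it has $*$ as a
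vertex and has at most $100$ edges. It \textit{carries} an arc if the arc
is properly homotopic to an edge path that meets $*$ only at its ends and
uses each edge at most twice.

\begin{lemma}
\label{lem:small}
There is a constant $c\geq1$, independent of $F$, such that any two vertices
carried by the same small graph are at distance at most $c$.
\end{lemma}

\begin{proof}
The two paths can be perturbed so that they meet only near vertices, and
at most once for each pair of passages through a vertex. So
$c=200^2+1$ will do.
\end{proof}

The constant $c$ is fixed from now on. We will often form an arc by going
from $*$ along an embedded stem to an embedded circle, once around the
circle, and back along the stem. Such a \textit{lasso} is homotopic to an
embedded arc. It is essential if the circle is neither trivial nor parallel
to $C$.

In the rest of this section and in the next, $F-C$ has a hyperbolic metric
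with a cusp at $*$ and with geodesic boundary. Vertices are represented by
geodesics, unless another path is specified. A path from $*$ to $*$ is
essential exactly when its lifts to $\mathbb{H}^2$ have distinct ideal
endpoints. This is the case for a path made of two geodesic rays that meet
transversely. The embedded arcs of this form are the unicorn arcs of
S.~Hensel, P.~Przytycki and R.~Webb \cite{HPW}.

Let $Q=Y\cup\gamma$, where $Y$ is an initial segment of an oriented arc
$y$, and $\gamma$ is a union of disjoint simple closed geodesics missing
$Y$. Either part may be empty. For an oriented arc $b$ whose underlying
arc is not $y$, define a vertex $b^Q$ by following $b$ until it first
reaches $Q-\{*\}$. If it reaches $Y$, return to $*$ along $Y$. If it
reaches $\gamma$, form a lasso around that component of $\gamma$. If it
reaches neither, put $b^Q=b$.

\begin{lemma}
\label{lem:stop}
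If $\dist(a,b)\leq r<\dist(a,y)$, then $\dist(a^Q,b^Q)\leq c(r+1)$, for any
orientations of $a$ and $b$.
\end{lemma}

\begin{proof}
Suppose that two arcs other than $y$ are disjoint or equal. Their initial
segments up to $Q$, together with $Y$ and at most two components of
$\gamma$, form a small graph. Apply Lemma~\ref{lem:small} at each step of a
shortest path from $a$ to $b$, and once more if an orientation must be
reversed.
\end{proof}

\section{The arc complex of a cover}
\label{sec:cover}

Let $p\colon\wt F\to F$ be a connected covering of degree $m$, and let
$\wt C$ be a boundary circle over $C$. We give $\wt F$ the lifted metric.
The essential point is that lifts of distant arcs must cross if they start
at the same cusp.

\begin{proposition}
\label{prop:cross}
There is a number $f(m)$, depending only on $m$, with the following
property. If oriented vertices $x$ and $y$ of $\A(F,C)$ have lifts $\wt x$
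and $\wt y$ that begin at $\wt C$ and do not cross, then
$\dist(x,y)\leq f(m)$.
\end{proposition}

\begin{proof}
Passing to a further cover, of degree at most $m!$ over $F$, we may assume
that $p$ is regular. The \textit{type} of a lift of an arc $b$ is the set of
lifts of $y$ to $\wt F$ that cross it. By regularity, the types of all lifts
of $b$ have the same cardinality $\nu(b)\leq m$. We will choose an arc that
minimizes $\nu$ locally, and then find a nearby arc with smaller $\nu$.

Put $r_0=0$ and $r_{i+1}=9c(r_i+1)$, and suppose that $\dist(x,y)>r_m+c$.
For $0\leq i\leq m$, the minimum of $\nu$ on the ball of radius $r_i$ about
$x$ lies between $1$ and $m$. It does not increase with $i$, so it is the
same for some $r=r_i$ and for $r_{i+1}$. Choose $a$ attaining it with
$\dist(a,x)\leq r$, and put $e=c(r+1)$. Then
\begin{equation}
\label{eq:min}
\dist(a,b)\leq 8e \quad\Longrightarrow\quad
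\nu(b)\geq\nu(a)\ \text{ and }\ \dist(b,y)>c .
\end{equation}
In particular $\dist(a,y)>r$, so Lemma~\ref{lem:stop} applies to $a$ and
$x$.

Orient $a$. Let $Y_1\subset\cdots\subset Y_n$ be the initial segments of
$y$ ending at its successive crossings with $a$, and put $u_j=a^{Y_j}$.
Consecutive terms of the sequence $a,u_1,\ldots,u_n,y$ are at distance at
most $c$. To see this, let $a_j$ be the initial segment of $a$ up to $Y_j$,
and apply Lemma~\ref{lem:small} to $a\cup Y_1$, to $a_j\cup Y_{j+1}$ and to
$a_n\cup y$. By \eqref{eq:min}, $\dist(a,u_n)>8e$. Let $j$ be the first
index with $\dist(a,u_j)>2e$, and $k$ the first with $\dist(a,u_k)>5e$.
Then $j<k$, and
\begin{equation}
\label{eq:levels}
2e<\dist(a,u_j)\leq 3e,\qquad \dist(a,u_k)\leq 6e,\qquad
\dist(u_j,u_k)>2c .
\end{equation}

A \textit{face} will mean a component of the complement of $a\cup Y_k$. A
face that is an open disk is the interior of a convex polygon, possibly
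with ideal vertices. Consecutive sides of the polygon on $a$ are separated
either by a side on $Y_k$ or just by an ideal vertex. We call such a side
or vertex a \textit{gate}. The rest of $y$ crosses the polygon in disjoint
\textit{chords}. Both ends of a chord lie on $a$-sides, except for the final
segment of $y$, which runs to an ideal vertex. The chords other than this
one are \textit{ordinary}.

\smallskip
\noindent\textit{Step 1. In a lift of a disk face, the lifts of $a$ that
contain its sides all have the same type.}

Suppose not. The gates at which the type changes divide the $a$-sides into
at least two \textit{runs}. Some run $\rho$ is joined by ordinary chords
only to itself and to its neighbors $\rho^-$ and $\rho^+$, which may
coincide. For if any ordinary chord joins distinct runs that are not
neighbors, we can take one that cuts off the fewest runs, and let $\rho$ be
a run that it cuts off.

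Join the gates at the two ends of $\rho$ by a geodesic $\delta$ across the
polygon, using a generic interior point of any gate that is a side. We
regard $\delta$ as an embedded segment in $F$. At most one of its ends is
ideal, since only one corner at $*$ lies between two ends of $a$. Joining
the ends of $\delta$ to $*$ along $Y_k$ gives a lasso or a unicorn arc
$b_0$. It is essential. Otherwise a lift of $\delta$ to $\mathbb{H}^2$
would join two lifts of $y$ that start at the same ideal point. A lift of
$a$ from that point separates these two, whereas $\delta$ misses $a$. The
small graph $a_k\cup Y_k\cup\delta$ shows that $\dist(b_0,u_k)\leq c$, so
$\dist(a,b_0)\leq 7e$.

List the points of $\delta\cap y$ in order along $\delta$. Include the two
ends, counting an ideal end as the initial point of $y$. There are more
than three points, for otherwise $\delta\cup y$ would be small, and
$\dist(b_0,y)\leq c$ would contradict \eqref{eq:min}. Each ordinary chord
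crossing $\delta$ joins $\rho$ to $\rho^-$ or to $\rho^+$, and those going
to one neighbor precede those going to the other. Cut the list where the
neighbor changes, and also next to the final segment of $y$ if that crosses
$\delta$. This gives at most three blocks. In each block, all points other
than the first and last lie on ordinary chords from $\rho$ to a single
neighbor.

Let $Y$ be the shortest initial segment of $y$ that contains $Y_k$ and
contains two points of one block. It meets $\delta$ in at most four points.
Choose two of these that lie in one block and have no other point of $Y$
between them, and let $\delta'\subset\delta$ join them. Closing $\delta'$
along $Y$ gives an arc $b$, which is essential for the same reason as
$b_0$. The graph $Y\cup\delta$ is small, so $\dist(a,b)\leq 8e$.

In $\mathbb{H}^2$, the path defining $b$ consists of a lift of $\delta'$
and rays contained in lifts of $y$. Any lift of $y$ that separates its
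ideal endpoints must therefore cross the interior of the lift of $\delta'$.
Thus one lift of $b$ to $\wt F$ has its type contained in both the type of
$\rho$ and the type of a neighbor of $\rho$. These are different sets of
cardinality $\nu(a)$. Hence $\nu(b)<\nu(a)$, contrary to \eqref{eq:min}.

\smallskip
\noindent\textit{Step 2. A face that has a side on $Y_j$, or has an ideal
vertex, is a disk.}

Otherwise it contains a simple closed curve that bounds no disk in the
face. This curve is nontrivial in $F$ because $a\cup Y_k$ is connected to
the cusp. It is not parallel to $C$ because it misses $a$. Form a lasso $b$
around it, with a stem that follows an initial part of $Y_j$, possibly
trivial, and then runs inside the face. The union of this lasso with
$a_j\cup Y_j$ is a small graph, and so is its union with $a_k\cup Y_k$.
Thus $b$ is within $c$ of both $u_j$ and $u_k$, contrary to
\eqref{eq:levels}.

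\smallskip
\noindent\textit{Step 3. The arc $\wt y$ belongs to a type that is constant
near $\wt C$.}

Put $X=a\cup Y_j$, including the point $*$. Add a point at each cusp of
$\wt F$, and let $\wt X$ be the component of $p^{-1}(X)$ containing the
cusp $\wt C$. At a given cusp, consider the lifts of $a$ that end there or
that meet a lift of $Y_j$ starting there. Any two of them are linked by a
chain of lifted faces of the kind in Step~2, so by Step~1 they have the
same type. As $\wt X$ is connected, all lifts of $a$ in $\wt X$ have one
type $S$.

Every lift of $y$ that meets $\wt X$ belongs to $S$. This is immediate if
it crosses a lift of $a$ in $\wt X$, as it does when it starts at a cusp of
$\wt X$. If it ends at such a cusp, its final segment is a chord of a lifted
disk face whose $a$-sides have type $S$, and the conclusion follows again.
In particular, $\wt y\in S$.

\smallskip
\noindent\textit{Step 4. An initial segment of $x$ gives a smaller type.}

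The complementary regions of $X$ have locally convex boundary. In each one
that is not a disk, take the closed geodesics homotopic to its boundary
cycles on $X$. Let $\gamma$ be the union of these geodesics, and let $Z$ be
the component of the complement of $\gamma$ that contains $X$. Then $Z-X$
consists of disks and of collars running from $X$ to $\gamma$. Consequently
the component $\wt Z$ of $p^{-1}(Z)$ containing $\wt X$ contains no other
component of $p^{-1}(X)$. Geodesics form no bigons, so none can enter and
leave a collar through $\gamma$ without meeting $X$. Every lift of $y$ that
meets $\wt Z$ therefore meets $\wt X$, and belongs to $S$.

Put $Q=Y_j\cup\gamma$. We have $a^Q=u_j$ and $a^\gamma=a$. Unless $x$
reaches $Y_j$ before meeting $\gamma$, we also have $x^Q=x^\gamma$. In that
case two applications of Lemma~\ref{lem:stop} give $\dist(a,u_j)\leq 2e$,
contrary to \eqref{eq:levels}. So $x$ has an initial segment in $Z$ that
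ends on $Y_j$, and $b=x^Q$ is this segment closed up along $Y_j$. As in
Step~1, a lift of $b$ is crossed only by lifts of $y$ that cross the
corresponding initial segment of $\wt x$. These belong to $S$, and $\wt y$
is not among them. Hence $\nu(b)<\nu(a)$. But Lemma~\ref{lem:stop} gives
$\dist(b,u_j)\leq e$, so $\dist(a,b)\leq 4e$. This contradicts
\eqref{eq:min}, and we conclude that $\dist(x,y)\leq r_m+c$.
\end{proof}

We now project arcs from $\wt F$ to $F$ by stopping at the first
self-crossing, a device that goes back at least to G.~McShane
\cite{McShane}.

\begin{theorem}
\label{thm:cover}
Put $k(m)=f(m)+2c$. To each oriented vertex $\wt a$ of $\A(\wt F,\wt C)$
one can assign a vertex $\ell(\wt a)$ of $\A(F,C)$ so that:
\begin{enumerate}
\item if $\wt a$ is a lift of $a$, then $\ell(\wt a)=a$;
\item if $\wt\varphi$ is a homeomorphism preserving $\wt C$ and covering
an orientation-preserving homeomorphism $\varphi$ of $F$, then
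$\ell(\wt\varphi(\wt a))=\varphi(\ell(\wt a))$;
\item $\dist(\ell(\wt a),\ell(\wt b))\leq k(m)\,(\dist(\wt a,\wt b)+1)$.
\end{enumerate}
In particular, lifting is a quasi-isometric embedding with constants
depending only on $m$ whenever $\wt C$ is the only circle over $C$.
\end{theorem}

\begin{proof}
If the geodesic $p(\wt a)$ is simple, let it be $\ell(\wt a)$. Otherwise
follow it until it first meets its earlier part, and return to $*$ along
that earlier part. The resulting lasso $\ell(\wt a)$ is essential, since it
is made of two geodesic rays meeting transversely. This gives (1).

For (2) it is enough to see that $\ell$ does not depend on the metric. The
finitely many self-crossings of $p(\wt a)$ persist and move continuously as
the metric varies. Each is a pair of times $t'<t$, and the lasso uses a pair
with least $t$. There is only one such pair, because two pairs $(t',t)$ and
$(t'',t)$ would give an earlier crossing at the times $t'$ and $t''$. So the
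lasso is locally constant on Teichm\"uller space, which is connected.

For (3) it suffices to obtain the bound $k(m)$ when $\wt a$ and $\wt b$ do
not cross. Let $\alpha$ and $\beta$ be the maximal embedded initial parts of
$p(\wt a)$ and $p(\wt b)$. Their closures carry $\ell(\wt a)$ and
$\ell(\wt b)$. If $\alpha$ and $\beta$ do not cross, Lemma~\ref{lem:small}
applies. So suppose that they do. They could also overlap, if they come from
opposite ends of one geodesic, but then all crossings precede the overlap
and it plays no part.

Let $\alpha_0$ be the initial segment of $\alpha$ up to its first crossing
with $\beta$, and let $\beta_1$ be the initial segment of $\beta$ ending at
the same point. Define $\beta_0$ and $\alpha_1$ symmetrically. Then
$x=\alpha_1\cup\beta_0$ and $y=\beta_1\cup\alpha_0$ are embedded essential
arcs. By Lemma~\ref{lem:small}, $x$ is within $c$ of $\ell(\wt a)$ and $y$
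is within $c$ of $\ell(\wt b)$. If $\alpha_0$ and $\beta_0$ end at the same
point, then $x=y$ and we are done. Otherwise they are disjoint away
from~$*$.

Lift $x$ and $y$ to paths $\wt\alpha_1\cup\wt\beta_0$ and
$\wt\beta_1\cup\wt\alpha_0$, where $\wt\alpha_1$ and $\wt\beta_1$ are
initial segments of $\wt a$ and $\wt b$. These two segments are disjoint,
and so are $\wt\alpha_0$ and $\wt\beta_0$. The lift of $\alpha$ containing
$\wt\alpha_0$ crosses $\wt b$, while the one containing $\wt\alpha_1$ does
not. As $\alpha$ is embedded, $\wt\alpha_0$ and $\wt\alpha_1$ are therefore
disjoint. The same goes for $\wt\beta_0$ and $\wt\beta_1$. So the lifted
paths are disjoint, and their geodesic representatives do not cross.
Proposition~\ref{prop:cross} gives $\dist(x,y)\leq f(m)$, which proves (3).
The last assertion follows from (1) and (3), since disjoint arcs have
disjoint lifts.
\end{proof}

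\section{The translation distance of a fibered knot}
\label{sec:distance}

We return to the notation of Section~\ref{sec:leveling}.

\begin{definition}
Let $(L,\pi)$ be a book in $N$.
\begin{enumerate}
\item Its \textit{translation distance} $d(L,\pi)$ is the minimum of
$\dist(a,\varphi(a))$, where $C$ ranges over the boundary circles of $F$
adjacent to $L$ and $a$ ranges over the vertices of $\A(F,C)$.
\item The manifold $N$ \textit{has bounded books} if there is a common upper
bound for the translation distances of all books in $N$.
\end{enumerate}
\end{definition}

The next proposition converts levels into a path; compare \cite{CMS}. The
averaging in its proof is familiar from the study of braid foliations and
open book foliations \cite{BM,IK}, and related estimates appear in
\cite{BS,Thompson,Stas,Cengiz}.

\begin{proposition}
\label{prop:levels}
If a book has a leveled surface $R$ of ratio $\kappa$, then its translation
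distance is at most $6c\kappa$.
\end{proposition}

\begin{proof}
Choose finitely many transverse pages, at least two, so that at most one
nontransverse page lies between consecutive ones. Cut $R$ along those arcs
of intersection with the chosen pages that have an end on a meridian of
$R$. A meridian meets each page only once, so each of these arcs joins
different boundary circles and is essential in $R$. Their ends divide the
meridians into intervals, which we call \textit{gaps}.

Give a piece $U$ with $q$ sides on the arcs the weight $q/2-\chi(U)$. The
weights are nonnegative and their sum is $-\chi(R)$. The piece $U$ contains
at most $q$ gaps. Unless it is a \textit{rectangle}, that is, a disk with
$q=2$, its weight is at least $q/6$. So at most $-6\chi(R)$ gaps lie outside
rectangles, and some meridian $\mu$ contains at most $6\kappa$ of these.

Let $C$ be the boundary circle of $F$ on the torus containing $\mu$. Lift
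one circuit of $\mu$ to the infinite cyclic cover $F\times\mathbb{R}$ of
$E$, together with the chosen arcs that start on it. Projecting to $F$
gives essential arcs $a_0,\ldots,a_n$ that start on $C$, with
$a_n=\varphi^{\pm1}(a_0)$. If $a_i$ ends on another boundary circle,
replace it by the lasso around that circle with stem $a_i$. Now each $a_i$
is a vertex of $\A(F,C)$.

If the gap between $a_i$ and $a_{i+1}$ lies in a rectangle, then the
rectangle lifts to $F\times\mathbb{R}$ and projects to a proper homotopy, so
$a_i=a_{i+1}$. The same is true if every page meeting the gap is transverse.
In the remaining case exactly one such page $F_t$ is nontransverse. As we
approach it from either side, the arc starting on $\mu$ converges to an
edge path in $R\cap F_t$ that uses no edge twice. Both paths lie in the
component of $R\cap F_t$ that meets $\mu$, which has at most eight edges by
condition (2). Adding at most two boundary circles of $F$, we obtain a small
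graph that carries $a_i$ and $a_{i+1}$. Lemma~\ref{lem:small} now gives
$\dist(a_0,a_n)\leq 6c\kappa$.
\end{proof}

\begin{lemma}
\label{lem:reduce}
Each of the following implies that $N$ has bounded books.
\begin{enumerate}
\item[(a)] A connected finite cover of $N$ has bounded books.
\item[(b)] $N$ is irreducible, and a nonempty union $T$ of disjoint
incompressible tori cuts it into pieces that have bounded books.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let the cover have degree $m$. Meridians lift to meridians, so a
book $(L,\pi)$ pulls back to a book $(\wt L,\wt\pi)$. The new page is a
connected $m$-fold cover of $F$, and the new monodromy covers $\varphi$.
Applying Theorem~\ref{thm:cover} to an arc that is moved least gives
\[
d(L,\pi)\leq k(m)\,\bigl(d(\wt L,\wt\pi)+1\bigr).
\]

For (b), if $L$ cannot be isotoped off $T$, then $d(L,\pi)\leq 6c$ by
Lemma~\ref{lem:essential} and Proposition~\ref{prop:levels}. Otherwise we
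may assume that $T\subset E$. The tori are incompressible and cannot be
isotoped into a page, so by the theorem of Roussarie and Thurston
\cite[Theorem~4]{Thurston} they can be made transverse to all pages. Then
$\pi$ restricts to a book $(L',\pi')$ in any piece $N'$ that contains a
component of $L$. Its page $F'$ is a $\pi_1$-injective subsurface of $F$,
which we may take to be preserved by $\varphi$. This page has boundary both
at $L$ and on $T$. It is not an annulus, since $N'$ would then be a solid
torus, so $\chi(F')<0$. Essential arcs of $F'$ with both ends on a circle
$C$ adjacent to $L'$ remain essential in $F$. Hence
$d(L,\pi)\leq d(L',\pi')$.
\end{proof}

Recall that a \textit{right-angled Artin group} is given by finitely many
generators, subject only to relations saying that certain pairs of them
commute.

\begin{lemma}
\label{lem:special}
The $3$-sphere has bounded books. So does every irreducible $N$ that fibers
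over the circle and whose fundamental group embeds in a right-angled Artin
group $A$.
\end{lemma}

\begin{proof}
A link in $S^3$ lies in a copy of $S^2\times(0,1)$. Lemmas~\ref{lem:thin}
and~\ref{lem:essential}(a) give a leveled surface of ratio at most $3$, and
Proposition~\ref{prop:levels} applies.

For the second statement, let $A_i$ be the subgroup of $A$ generated by all
generators but the $i$th. An element $g$ that is conjugate into every $A_i$
is trivial. Indeed, the retraction $A\to A_i\subset A$ killing the $i$th
generator preserves the conjugacy class of $g$, and the composition of all
these retractions is the trivial homomorphism.

The group $A$ is an HNN extension of $A_i$, so $\pi_1(N)$ acts on the
associated tree. The standard construction of dual surfaces
\cite[Proposition~2.3.1]{CS} gives a properly embedded incompressible
surface $P_i\subset N$ such that the fundamental group of each component of
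$N-P_i$ fixes a vertex, and so is conjugate into $A_i$. We take $P_i$ to be
empty if $\pi_1(N)$ itself fixes a vertex. Let $P$ be a connected fiber of
$N$. These finitely many surfaces are chosen independently of any book.

Now let $(L,\pi)$ be a book. If there is one of these surfaces that $L$
cannot be isotoped off, Lemma~\ref{lem:essential}(b) gives a leveled surface
of bounded ratio. Otherwise each component of $L$ is conjugate into every
$A_i$, so it is null-homotopic in $N$. Moreover, $L$ can be moved into a
product $P\times(0,1)$. By Lemma~\ref{lem:thin}, there is a leveled surface
of bounded ratio, or a component of $L$ is isotopic to a simple closed curve
in $P$. Such a curve is null-homotopic in $P$, so it bounds a disk, and
Lemma~\ref{lem:essential}(a) applies. In every case
Proposition~\ref{prop:levels} bounds $d(L,\pi)$ in terms of $N$.
\end{proof}

We use two further results; see \cite{AFW} for an account of both. The
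first is the Geometrization Theorem of W.~Thurston and G.~Perelman. It says
that an irreducible $N$ can be cut along a possibly empty union of disjoint
incompressible tori into pieces that are Seifert fibered or have hyperbolic
interior of finite volume. The second is due to Agol
\cite{Agol1,Agol2} and Wise \cite{Wise}, using work of F.~Haglund and
D.~Wise \cite{HW}. It says that each such hyperbolic piece has a finite
cover that fibers over the circle and whose fundamental group embeds in a
right-angled Artin group.

\begin{theorem}
\label{thm:main}
Every compact connected orientable $3$-manifold whose boundary is empty or
consists of tori has bounded books.
\end{theorem}

\begin{proof}
If $N$ is reducible, use Lemma~\ref{lem:essential}(a) and
Proposition~\ref{prop:levels}. If it is irreducible, geometrization and
Lemma~\ref{lem:reduce}(b) allow us to assume that it is hyperbolic or
Seifert fibered.

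In the hyperbolic case, apply Lemma~\ref{lem:special} to the cover given by
Agol and Wise, and then apply Lemma~\ref{lem:reduce}(a). A Seifert fibered
manifold with nonempty boundary is finitely covered by $\Sigma\times S^1$,
where $\Sigma$ has nonempty boundary. The fundamental group of this product
is itself a right-angled Artin group, so the same two lemmas apply.

A closed Seifert fibered manifold is finitely covered by $S^3$, by
$S^2\times S^1$, or by an orientable circle bundle over an orientable
surface of positive genus. The first two have been treated. The third is
irreducible, and a vertical torus over a nonseparating curve is
incompressible and cuts it into a product $\Sigma\times S^1$. So it has
bounded books by Lemma~\ref{lem:reduce}(b). A last application of
Lemma~\ref{lem:reduce}(a) completes the proof.
\end{proof}

A fibered link in a closed manifold is a book, and $\A(F,C)$ is a
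subcomplex of the full arc complex of $F$. Only two fibers were excluded by
our standing assumption: the disk, which has no essential arcs, and the
annulus, which has just one. Theorem~\ref{thm:main} therefore gives the
bound conjectured by Schleimer.

\begin{corollary}
\label{cor:main}
For every closed connected orientable $3$-manifold $M$ there is a constant
$t(M)$ with the following property. If $K$ is a fibered knot or link in $M$
whose fiber is not a disk, then the translation distance of its monodromy
in the arc complex of the fiber is at most $t(M)$. The same bound holds in
the complex of arcs and curves.
\end{corollary}

\end{document}
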